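\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\bH}{\mathbb H}
\newcommand{\HC}{\mathbb{HC}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cc}{\mathcal C_c}
\newcommand{\Iso}{\mathrm{Iso}}\newcommand{\fin}{\mathrm{fin}}\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
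\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{Traces and Chern characters of Steinberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the Hochschild homology of the Steinberg algebra of an arbitrary ample groupoid $\cG$ with the homology of $\cG$ with coefficients in its isotropy. For Hausdorff $\cG$ and a ground ring containing $\Q$, we prove that all Chern characters of algebraic $K$-theory classes are supported on isotropy of finite order. This extends the complex Bass conjecture from groups to groupoids and from $K_0$ to higher $K$-theory. We then disprove the integral trace conjecture of Arnone, Corti\~nas and Mukherjee. We show that it does hold up to torsion if $\cG$ is torsionfree, and exactly if the nontrivial isotropy is discrete.
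\end{abstract}
\maketitle

\section{Introduction}

Let $\cG$ be an ample groupoid with unit space $X$ and let $k$ be a commutative unital ring. If a space $Z$ has a basis of compact open sets, $\cc(Z)$ denotes the $k$-span of the characteristic functions of its compact open subsets. Convolution turns $\cc(\cG)$ into the \emph{Steinberg algebra} $\cA_k(\cG)$ \cite{stein}. The isotropy $\cG^{\Iso}=\{g: r(g)=s(g)\}$ is the union of the open set $\cG^{\fin}$ of elements of finite order and its complement $\cG^\infty$. We call $\cG$ \emph{torsionfree} if $\cG^{\fin}=X$.

For an open or closed conjugation invariant subset $W\subset\cG^{\Iso}$, put
\[
\Gamma(W)_n=\{(g_0,\dots,g_n)\in\cG^{(n+1)}: g_0\cdots g_n\in W\}.
\]
Then $\cc(\Gamma(W))$ is a cyclic module. Its Hochschild homology is the groupoid homology $H_*(\cG,W)$ with coefficients in $\cc(W)$ \cite[Section 5.2]{acm}, and we write $HC_*(\cG,W)$ for its cyclic homology. For $W=X$ and $W=\cG^{\Iso}$ one gets the modules $\bH(\cG)$ and $\bH^{\cyc}(\cG)$ of Arnone, Corti\~nas and Mukherjee. By their Theorem 1.1, the relative complex $C^{\cyc}(\cA_k(\cG)/\cA_k(X))$ computes the Hochschild and cyclic homology of $\cA_k(\cG)$. For Hausdorff $\cG$ that theorem also says that $\bH(\cG)$ is a direct summand of this complex, and provides a surjection
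\begin{gather*}
\mu:C^{\cyc}(\cA_k(\cG)/\cA_k(X))\to\bH^{\cyc}(\cG),\\
\mu(a_0\otimes\cdots\otimes a_n)(g_0,\dots,g_n)=a_0(g_0)\cdots a_n(g_n).
\end{gather*}

A compact open set $K=K^{-1}\subset\cG$ defines a length: $|g|$ is the least number of factors from $K$ needed to write $g$. Units have length $0$, and $|g|=\infty$ if there is no such factorization. Let $\Gamma(W)^{\le m}\subset\Gamma(W)$ be the open cyclic subspace where $\sum_i|g_i|\le m$. We write $S$ for Connes' periodicity operator and $\ch_{i,n}:K_i\to HC_{i+2n}$ for the Chern characters. Thus $\ch_{0,0}=D_0$ is the Dennis, or Hattori--Stallings, trace. Our main result is this.

\begin{thm}\label{thm:main}
Let $\cG$ be an ample groupoid.
\begin{enumerate}[i)]
\item The map $\mu$ is defined and bijective, whether or not $\cG$ is Hausdorff. Hence $HH_*(\cA_k(\cG))=H_*(\cG,\cG^{\Iso})$ and $HC_*(\cA_k(\cG))=HC_*(\cG,\cG^{\Iso})$.
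\end{enumerate}
Suppose in addition that $\cG$ is Hausdorff and that $\Q\subset k$.
\begin{enumerate}[i)]\setcounter{enumi}{1}
\item For every $K$, the operator $S$ is nilpotent of order $o(m)$, as $m\to\infty$, on the cyclic homology of $\cc(\Gamma(\cG^\infty)^{\le m})$.
\item $HC_*(\cG,\cG^{\fin})$ is a submodule of $HC_*(\cA_k(\cG))$, and for all $i,n\ge0$
\[
\ch_{i,n}\bigl(K_i(\cA_k(\cG))\bigr)\subset HC_{i+2n}(\cG,\cG^{\fin}).
\]
If $\cG$ is torsionfree, the right hand side is the summand $\bigoplus_{j\ge0}H_{i+2n-2j}(\cG)$.
\item For every $d$ there is an integer $\ell$, depending on $d$ alone, with the following property. If the entries of an idempotent matrix $e$ over $\cA_k(\cG)$ are supported in a union of $d$ compact open bisections, then $D_0(e)$ lies in the summand of $HH_0(\cA_k(\cG))$ given by the isotropy elements of order less than $\ell$.
\end{enumerate}
\end{thm}

The four parts are Theorems \ref{thm:mu}, \ref{thm:nil}, \ref{thm:chern} and \ref{thm:order}. Part i) is elementary. It is the ample counterpart of results of Brylinski and Nistor \cite{bn} and Crainic \cite{crainic} on smooth convolution algebras. It shows that the Burghelea decomposition of \cite[Theorem 1.1 iv)]{acm} computes the Hochschild homology of the algebra itself. In contrast, the splitting of $\bH(\cG)$ does need the Hausdorff hypothesis (Example \ref{ex:nonhaus}). The length filtration in part ii) cannot be omitted, even for groups \cite{burghelea}.

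For a group, $k=\mathbb C$ and $i=n=0$, part iii) is the complex Bass conjecture \cite{bass}, recently proved by OpenAI \cite{oai1}; see \cite{oai2} for its $\ell^1$ version. This is the closest earlier work. To our knowledge, the case $i>0$ is new even for groups; Bass conjectures for higher Chern characters are studied in \cite{jor}. For groupoids, \cite[Theorem 1.9]{acm} locates the image of $D_0$ for pseudo-free Exel--Pardo groupoids of certain torsionfree groups satisfying the Farrell--Jones conjecture. The $K$-theory computations behind that result have since been extended in \cite{cl}.

The use of nilpotence of $S$ to kill traces is due to Eckmann \cite{eckmann} and Emmanouil \cite{emmanouil}. From \cite{oai1} comes the insight that only cycles with connected support in a fixed graph of bounded degree matter, and that the number of such supports grows only exponentially. Step functions and exponentially weighted averages, which we use in Section \ref{sec:loops}, also appear in \cite{oai2}. Those papers show that a complex number vanishes by making it arbitrarily small. For a groupoid the trace lies in a module of coinvariants, where a nonzero class may have arbitrarily small representatives, so we need a different mechanism. We map a universal space of loops into a compact dynamical system whose attractor has small dimension. The tools are Maurey's sampling argument \cite{pisier}, the mean shift iteration \cite{cm}, and the covering method of Douady and Oesterl\'e \cite{do}.

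Next we take $k=\Z$. Conjecture 1 of \cite{acm} asserts that every Hausdorff ample groupoid satisfies
\begin{equation}\label{eq:conj}
D_0\bigl(K_0(\cA_\Z(\cG))\bigr)\subset H_0(\cG).
\end{equation}

\begin{thm}\label{thm:integral}
Let $\cG$ be a Hausdorff ample groupoid.
\begin{enumerate}[i)]
\item If $\cG$ is torsionfree, then \eqref{eq:conj} holds modulo the torsion subgroup of $HH_0(\cA_\Z(\cG))$.
\item If $\cG^{\Iso}\setminus X$ is discrete, then \eqref{eq:conj} holds.
\item In general \eqref{eq:conj} is false. It fails for the Exel--Pardo groupoid of a pseudo-free action of the cyclic group $C_6$ on the graph with one vertex and three loops.
\end{enumerate}
\end{thm}

These are Corollary \ref{coro:tf} and Theorems \ref{thm:discrete} and \ref{thm:counter}. Part ii) covers all the groupoids of \cite[Theorem 1.1 iv)]{acm}. We leave three questions open: whether Theorem \ref{thm:main} ii) extends to non-Hausdorff groupoids, whether \eqref{eq:conj} holds exactly in the torsionfree case, and whether it always holds modulo torsion (see Remark \ref{rem:open}).

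Section \ref{sec:prelis} collects the standard facts we need, and Section \ref{sec:hh} treats the map $\mu$. Section \ref{sec:loops} is the core of the paper. It involves no groupoids, and proves a nilpotence theorem for loops in graphs of bounded degree. Section \ref{sec:chern} deduces the rest of Theorem \ref{thm:main} from it, and Section \ref{sec:integral} proves Theorem \ref{thm:integral}.

\section{Preliminaries}\label{sec:prelis}

As in \cite{acm}, compact spaces are Hausdorff by definition, and $X$ is Hausdorff although $\cG$ need not be. We put $\T=\R/\Z$ and $x_+=\max(x,0)$.

\subsection{Compactly supported functions}
The following standard lemma needs no Hausdorff hypothesis.

\begin{lem}\label{lem:exact}
Let $Z$ have a basis of compact open sets and let $F\subset Z$ be closed. Then $0\to\cc(Z\setminus F)\to\cc(Z)\to\cc(F)\to0$ is exact.
\end{lem}
\begin{proof}
A compact open subset of $F$ is a finite disjoint union of compact open sets $L$, each contained in some compact open $K\subset Z$. Such an $L$ is the intersection of $F$ with a clopen subset of $K$. So restriction is onto.

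Suppose that $f=f_1+\dots+f_n$ vanishes on $F$, where $f_i\in\cc(K_i)$ and $K_i$ is compact open. The compact open set where $f_n\neq0$ is contained in $(Z\setminus F)\cup\bigcup_{i<n}K_i$. Partition it into compact open pieces, each inside one of these open sets. This writes $f$ as an element of $\cc(Z\setminus F)$ plus an element of $\sum_{i<n}\cc(K_i)$. By induction, $f\in\cc(Z\setminus F)$.
\end{proof}

\subsection{Cyclic homology}\label{subsec:hc}
The realization $|F|$ of a cyclic set carries a natural $\T$-action. We have $HC_*(\Q[F])=H_*^{\T}(|F|,\Q)$, and $S$ is the cap product with a generator $c$ of $H^2(B\T,\Q)$ \cite[Sections 7.1 and 7.2]{loday}. Write $V\times P$ for the degreewise tensor product of two cyclic $\Q$-modules.

\begin{lem}\label{lem:kunneth}
If $S^n=0$ on $HC_*(P)$, then $S^{2n}=0$ on $HC_*(V\times P)$.
\end{lem}
\begin{proof}
By \cite[Section 4.3]{loday}, $HC_*(V\times P)$ is isomorphic, compatibly with $S$, to the cyclic homology of the tensor product $V\otimes P$ of mixed complexes. Moreover the cyclic complexes fit into an exact sequence
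\[
0\to\HC(V\otimes P)\to\HC(V)\otimes\HC(P)\xrightarrow{S\otimes1-1\otimes S}\HC(V)\otimes\HC(P)\to0 .
\]
The operator $1\otimes S$ acts on this sequence and restricts to $S$ on the first term. Its $n$-th power kills the homology of the other two terms. The lemma follows from the long exact sequence.
\end{proof}

\begin{lem}\label{lem:chern}
Let $A$ be a $k$-algebra with local units, $i\ge0$ and $\xi\in K_i(A)$. There are a finite set $\Sigma\subset A$ and cycles $z_n$ in the cyclic bicomplex of $A$ such that $z_n$ represents $\ch_{i,n}(\xi)$, $Sz_{n+1}=z_n$, and the components of $z_n$ are linear combinations of tensors $a_0\otimes\cdots\otimes a_j$ with $j\le i+2n$ and all $a_l\in\Sigma$. If $\xi$ is the class of an idempotent matrix $e$, one can take for $\Sigma$ the set of its entries.
\end{lem}
\begin{proof}
We may assume that $A$ is unital. For $\xi=[e]$, the standard cycles have as components multiples of the generalized traces $\tr(e^{\otimes j+1})$ \cite[Section 8.3]{loday}.

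For $i>0$, the Hurewicz image of $\xi$ comes from $H_i(H)$ for some $H=GL_p(A)$. The Chern characters are the truncations of its image under the following maps, where $HN$ is negative cyclic homology \cite[Sections 8.4 and 11.4]{loday}:
\[
H_i(H)\to HN_i(k[H])\to HN_i(M_pA)\xrightarrow{\tr}HN_i(A).
\]
The first arrow is obtained by taking $H$-coinvariants of a lifting of the homogeneous bar complex $k[H^{\bullet+1}]$ to its negative cyclic complex, and then sending $(h_0,\dots,h_j)$ to $h_j^{-1}h_0\otimes h_0^{-1}h_1\otimes\cdots\otimes h_{j-1}^{-1}h_j$. By acyclic models, the lifting can be chosen natural for all maps of the underlying set $H$. It then sends a tuple to chains that involve only the entries of that tuple. A cycle in the bar complex involves finitely many tuples, which gives $\Sigma$.
\end{proof}

\subsection{Dimension and equivariant cohomology}\label{subsec:dim}
We use the following properties of the covering dimension of separable metrizable spaces; see \cite[Chapter VII]{hw} and \cite[Sections 1.5 and 1.12]{engelking}.
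\begin{enumerate}[(D1)]
\item It is at most the Hausdorff dimension of any compatible metric.
\item If a compact space maps continuously to a zero-dimensional space with fibers of dimension $\le D$, then it has dimension $\le D$.
\item It is preserved by continuous open surjections with finite fibers.
\item A countable union of closed subsets of dimension $\le D$ has dimension $\le D$.
\end{enumerate}
For a compact $\T$-space $Z$, let $H^*_\T(Z)$ be the rational \v Cech cohomology of the Borel construction. This functor is \emph{continuous}: it turns inverse limits of compact $\T$-spaces into direct limits.

\begin{lem}\label{lem:gysin}
If $Z$ is a compact metrizable $\T$-space without fixed points and $\dim Z\le D$, then $H^j_\T(Z)=0$ for $j\ge D$.
\end{lem}
\begin{proof}
The class $c$ vanishes on each orbit, since stabilizers are finite. By continuity it vanishes on an invariant neighborhood of each orbit. Finitely many of these cover $Z$, so $c$ is nilpotent. The Gysin sequence $H^{j+1}(Z)\to H^j_\T(Z)\xrightarrow{c}H^{j+2}_\T(Z)$ shows that multiplication by $c$ is injective for $j\ge D$.
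\end{proof}

\section{The Hochschild complex of a Steinberg algebra}\label{sec:hh}

\begin{thm}\label{thm:mu}
For every ample groupoid, $\mu$ is an isomorphism of semicyclic modules.
\end{thm}
\begin{proof}
By \cite[Section 3]{acm}, the source of $\mu$ in degree $n$ is $\cc(\cG^{(n+1)})/I$. Here $I$ is spanned by the commutators
\[
[\chi_V,f]=\bigl(\chi_V(r(g_0))-\chi_V(s(g_n))\bigr)f,
\]
with $V\subset X$ compact open. Let $O\subset\cG^{(n+1)}$ be the open set where $r(g_0)\ne s(g_n)$. Its complement is $\Gamma(\cG^{\Iso})_n$, and the formula for $\mu$ is restriction to this complement. By Lemma \ref{lem:exact} it suffices to prove that $I=\cc(O)$.

Commutators vanish outside $O$, so $I\subset\cc(O)$ by the same lemma. Conversely, since $X$ is Hausdorff, every compact open subset of $O$ is a finite disjoint union of compact open sets $L$ on which $r(g_0)\in V$ and $s(g_n)\notin V$, for some $V$ depending on $L$. Then $\chi_L=[\chi_V,\chi_L]\in I$. Compatibility with faces and cyclic operators is immediate on tensor products of characteristic functions of bisections.
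\end{proof}

\begin{ex}\label{ex:nonhaus}
If $\cG$ is not Hausdorff, then $H_0(\cG)\to HH_0(\cA_\Q(\cG))$ need not be injective. Let $X=(\Z\times\{0,1,2\})\cup\{\infty\}$. The points other than $\infty$ are isolated, and the sets $T_n=\{(i,a):i\ge n\}\cup\{\infty\}$ form a neighborhood basis of $\infty$. Let $t$ be the shift of the first coordinate and let $\sigma$ exchange the values $1$ and $2$ of the second. Let $\cG$ be the groupoid of germs of the group $\langle t,\sigma\rangle$.

Give $(i,0)$ mass $-2$, give $(i,1)$ and $(i,2)$ mass $1$, and give each $T_n$ mass $0$. This defines an invariant finitely additive function on compact open sets, so $\chi_{\{(0,0)\}}$ is nonzero in $H_0(\cG)$.

Let $B_n$ be the bisection of germs of $\sigma$ over $T_n$. Then $B_0$ and $B_1$ are conjugate under $t$, so $\chi_{B_0}-\chi_{B_1}$ vanishes in $HH_0$. The set $B_0\setminus B_1$ consists of the unit $(0,0)$ and two isolated arrows with distinct source and range, whose characteristic functions are commutators. Thus $\chi_{\{(0,0)\}}$ vanishes in $HH_0$.
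\end{ex}

\section{Loops in graphs of bounded degree}\label{sec:loops}

Fix integers $d\ge2$ and $m\ge1$. Implied constants depend only on $d$, and ``$m$ large'' means large in terms of $d$.

\subsection{The cyclic set of short loops}\label{subsec:loops}
A \emph{pair} $(Y,g)$ consists of a connected simple graph $Y$ with degrees $\le d$ and an automorphism $g$ of $Y$. We identify $Y$ with its set of vertices. A ball of radius $R$ in $Y$ has at most $d^{R+1}$ elements. For $\ell\le\infty$, the pair is \emph{$\ell$-free} if every orbit of $g$ has at least $\ell$ elements.

Consider pairs with a fixed finite number of marked vertices $y_0,y_1,\dots$, such that these vertices and $gy_0$ lie within a prescribed distance of $y_0$. For $R$ at least this distance, the \emph{$R$-type} is the isomorphism class of the $R$-ball around $y_0$, together with the marking and the partial map induced by $g$. There are finitely many $R$-types. By K\"onig's lemma, the isomorphism classes of marked pairs form the inverse limit of these finite sets. This is a compact, metrizable, zero-dimensional space, in which $\ell$-freeness is a closed condition.

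A \emph{$j$-loop} in $(Y,g)$ is a sequence $x=(x_i)_{i\in\Z}$ of vertices such that
\[
x_{i+j+1}=gx_i,\qquad \sum_{i=0}^j\dist(x_i,x_{i+1})\le m .
\]
Let $\cE^\ell_j$ be the compact space of isomorphism classes of triples $(Y,g,x)$ with $(Y,g)$ $\ell$-free, the marked vertices being $x_0,\dots,x_j$. The $i$-th face omits, and the $i$-th degeneracy repeats, the terms whose index is $i$ modulo $j+1$. The cyclic operator replaces $x_i$ by $x_{i-1}$. Its $(j+1)$-st power is the identity, because $g$ is an automorphism of the pair. So $\cE^\ell$ is a cyclic space. All its simplices of dimension $>m$ are degenerate.

For $m\le\ell<\infty$, identify $a,a'\in\cE^\ell_j$ if $\alpha(a)$ and $\alpha(a')$ have the same $\ell$-type for every structure map $\alpha:\cE_j^\ell\to\cE^\ell_i$ with $i\le m$. The quotient $F^\ell$ is a degreewise finite cyclic set, and the projection $\cE^\ell\to F^\ell$ is locally constant. The inclusions $\cE^{\ell+1}\subset\cE^\ell$ induce maps $F^{\ell+1}\to F^\ell$. The goal of this section is the following.

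\begin{thm}\label{thm:loops}
There is a function $\omega(m)=O(m/\log\log m)$ such that for every large $m$ there is a finite $\ell=\ell(d,m)$ with $S^{\omega(m)}=0$ on $HC_*(\Q[F^\ell])$.
\end{thm}

A \emph{path} in $(Y,g)$ is a right continuous step function $\gamma:\R\to Y$ with $\gamma(t+1)=g\gamma(t)$, whose jumps in $(0,1]$ have total length $\le m$. A $j$-loop $x$ and a point $(t_0,\dots,t_j)\in\Delta^j$ define the path that takes the values $x_0,\dots,x_j$ on consecutive subintervals of $[0,1)$ of lengths $t_0,\dots,t_j$. This identifies $|\cE^\infty|$ with the set of isomorphism classes of $\infty$-free pairs equipped with a path. The action of $\T$ is by translation in $t$. We give $|\cE^\infty|$ the quotient topology from $\cE^\infty_m\times\Delta^m$.

\begin{lem}\label{lem:limit}
The equivariant map $|\cE^\infty|\to\varprojlim_\ell|F^\ell|$ is a homeomorphism.
\end{lem}
\begin{proof}
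It is a continuous map from a quasi-compact space to a Hausdorff space, so it suffices to show that it is bijective. Given $(p_\ell)$ in the limit, the preimages of the $p_\ell$ in $\cE^\ell_m\times\Delta^m$ form a decreasing sequence of nonempty compact sets. Their intersection lies in $\cE^\infty_m\times\Delta^m$, which proves surjectivity.

Each point of a realization is uniquely given by a nondegenerate simplex and an interior point of it. Any two distinct nondegenerate simplices of $\cE^\infty$ remain distinct and nondegenerate in $F^\ell$ for large $\ell$. This proves injectivity.
\end{proof}

\subsection{Paths as vectors}\label{subsec:vectors}
Fix a pair $(Y,g)$. Let $\cL$ be the real Hilbert space of functions $u$ on $Y\times\R$ such that
\[
u(gy,t+1)=u(y,t),\qquad \|u\|^2=\int_0^1\sum_{y\in Y}u(y,t)^2\,dt<\infty .
\]
Any interval of length one gives the same norm, so translations in $t$ are isometries. Put $q=d^4$ and $C=8q\log q$. For a path $\gamma$, define
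\[
f_\gamma(y,t)=\int_t^{t+1}\dist(y,\gamma(t'))\,dt',\qquad
w_\gamma=(q^{-f_\gamma}-q^{-2m})_+,\qquad
u_\gamma=\frac{2w_\gamma}{\|w_\gamma\|}.
\]
The function $f_\gamma$ is $m$-Lipschitz in $t$, and $|f_\gamma(y,t)-\dist(y,\gamma(t))|\le m$. It follows that $\|w_\gamma\|\ge q^{-m}/2$ and that
\begin{equation}\label{eq:support}
u_\gamma(y,t)\ne0\ \Longrightarrow\ \dist(y,\gamma(t))<3m .
\end{equation}

\begin{lem}\label{lem:compare}
For each path $\gamma$ there is $\phi_\gamma\in\cL$ of norm $\le1$ such that
\[
\|u_\gamma-u_\lambda\|\le C\,\|\phi_\gamma\cdot(f_\gamma-f_\lambda)\|
\]
for every path $\lambda$ with $\sup|f_\gamma-f_\lambda|\le1$.
\end{lem}
\begin{proof}
Let $v$ equal $q^{-f_\gamma}$ where $f_\gamma\le2m+1$ and $0$ elsewhere. Both $w_\gamma$ and $w_\lambda$ vanish where $v$ does, so the mean value theorem gives $|w_\gamma-w_\lambda|\le (q\log q)\,v\,|f_\gamma-f_\lambda|$. For each $t$, the function $v(\cdot,t)$ is supported in a ball of radius $3m+1$. Hence
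\[
\|v\|\le\|w_\gamma\|+q^{-2m}d^{(3m+2)/2}\le\|w_\gamma\|+q^{-m}/2\le2\|w_\gamma\|.
\]
Since $\|u_\gamma-u_\lambda\|\le4\|w_\gamma-w_\lambda\|/\|w_\gamma\|$, we may take $\phi_\gamma=v/(2\|w_\gamma\|)$.
\end{proof}

A \emph{grid} is a partition of $[0,1)$ obtained by cutting each $I_i=[\frac{i-1}m,\frac im)$ into $b_i\ge1$ equal half-open cells, where $\sum_ib_i\le2m$. A path is \emph{basic} if it is constant on the cells of some grid. There are at most $4^m$ grids. For each of them there are at most $\binom{3m}{m}\le 8^m$ choices for the lengths of the jumps. So at most $(32d)^m$ basic paths take a given value at $0$. Define a measure $\nu$ on paths by
\[
\int\varphi\,d\nu=\sum_{\beta\text{ basic}}\int_0^1\varphi\bigl(\beta(\cdot+\theta)\bigr)\,d\theta .
\]
Translation by $1$ permutes the basic paths, so $\nu$ is invariant under all translations. Put $N=d^{9m+1}(32d)^m=e^{O(m)}$.

\begin{lem}\label{lem:net}\leavevmode
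\begin{enumerate}[i)]
\item For $u\in\cL$, the set of paths $\lambda$ with $\|u-u_\lambda\|<\sqrt2$ has measure $\le N$. Any two of its elements satisfy $\dist(\lambda(t),\lambda'(t))\le8m$ for all $t$.
\item For every path $\gamma$, the set of paths $\lambda$ with $\|u_\gamma-u_\lambda\|\le2C/\sqrt m$ has measure $\ge m^{-3/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
i) The vectors $u_\lambda$ and $u_{\lambda'}$ have norm $2$ and distance $<2\sqrt2$, so they are not orthogonal. By \eqref{eq:support}, each interval $[t,t+1]$ contains a $t'$ with $\dist(\lambda(t'),\lambda'(t'))<6m$. This gives the second assertion. Fix $\lambda'$ in the set. If $\beta(\cdot+\theta)$ is also in it and $0\le\theta\le1$, then $\beta(0)$ is within $9m$ of $\lambda'(0)$. At most $N$ basic paths $\beta$ have this property.

ii) Let $V(J)$ be the total length of the jumps of $\gamma$ in the interior of an interval $J$. The integers $b_i=\max(1,V(I_i))$ define a grid. For each of its cells put $\epsilon_J=|J|\,V(J)$. Then $\sum_{J\subset I_i}\epsilon_J\le1/m$, so
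\[
\sum_J\epsilon_J\le1,\qquad\sum_J\epsilon_J^2\le1/m .
\]
Choose points $\xi_J\in J$ independently and uniformly. Let $\beta$ equal $\gamma(\xi_J)$ on $J$, and extend it by $\beta(t+1)=g\beta(t)$. By the triangle inequality $\beta$ is a path, and it is basic.

Fix $(y,t)$. Then $(f_\beta-f_\gamma)(y,t)=\sum_JX_J$, where
\[
X_J=\int_{(J+\Z)\cap[t,t+1)}\bigl(\dist(y,\beta(t'))-\dist(y,\gamma(t'))\bigr)\,dt' .
\]
The $X_J$ are independent and $|X_J|\le\epsilon_J$. They have mean zero, except possibly for the single cell with $t\in J+\Z$. Therefore $|f_\beta-f_\gamma|\le1$ always, and $(f_\beta-f_\gamma)(y,t)^2$ has expectation $\le1/m$. By Lemma \ref{lem:compare} and Fubini's theorem, some basic $\beta$ satisfies $\|u_\gamma-u_\beta\|\le C/\sqrt m$.

Translating $\beta$ by $\theta\in[0,m^{-3/2}]$ changes $f_\beta$ by at most $m^{-1/2}$. By Lemma \ref{lem:compare}, it moves $u_\beta$ by at most $C/\sqrt m$.
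\end{proof}

\subsection{The mean shift}\label{subsec:shift}
From now on $m$ is large. Put $a=\lceil m/\sqrt{\log m}\rceil\ge4$ and, for $z\ge0$,
\[
h(z)=\frac{(1-z)_+}{z+1/m},\qquad\Psi=h^a,\qquad\psi=-\Psi'.
\]
The function $\Psi$ is convex, nonincreasing, of class $C^3$, and zero on $[1,\infty)$. On $[0,1)$ we have
\[
\frac{\psi}{\Psi}=\frac a{1-z}+\frac a{z+1/m}\ge a,\qquad
\frac{\Psi''}{\psi}=\frac{a-1}{1-z}+\frac{a+1}{z+1/m}.
\]
On $[\frac12,1)$ we have $h\le1$, $|h'|\le4$ and $h''\le16$. Consequently
\begin{equation}\label{eq:kernel}
z\Psi''\le2a\psi\ \text{ and }\ \Psi''\le2am\psi\ \text{ on }[0,\tfrac12],\qquad
\Psi''\le16a^2\ \text{ on }[\tfrac12,1].
\end{equation}
For $u\in\cL$, write $z_\lambda=\|u-u_\lambda\|^2$ and set
\[
\rho(u)=\int\Psi(z_\lambda)\,d\nu,\qquad
Z(u)=\int\psi(z_\lambda)\,d\nu,\qquad
\Theta(u)=\frac1{Z(u)}\int\psi(z_\lambda)\,u_\lambda\,d\nu ,
\]
the last where $Z(u)>0$. Choose $L=L(d,m)$ so that every $u_\gamma$ is bounded by $L$ and is $L$-Lipschitz in $t$. Let $U=U(Y,g)$ be the set of $u\in\cL$ such that
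\begin{enumerate}[(a)]
\item $|u|\le L$ and $u$ is $L$-Lipschitz in $t$;
\item $\dist(y,y')\le15m$ whenever $u(y,t)u(y',t')\ne0$ and $|t-t'|\le1$;
\item $\rho(u)\ge16N$.
\end{enumerate}
On $U$ we have $Z\ge a\rho\ge16aN$, so $\Theta$ is defined there. Translations preserve $U$ and commute with $\Theta$. For $u\in U$, let $\supp u$ be the set of $y$ such that $u(y,t)\ne0$ for some $t\in[0,1]$. It is nonempty, since $\rho(0)=0$. By (b), it has diameter $\le15m$ and its elements satisfy $\dist(y,gy)\le15m$.

\begin{lem}\label{lem:invariant}
Every $u_\gamma$ lies in $U$. If $u\in U$, then $\Theta(u)\in U$ and $\supp\Theta(u)$ meets $\supp u$.
\end{lem}
\begin{proof}
The vector $u_\gamma$ satisfies (a) by the choice of $L$ and (b) by \eqref{eq:support}. By Lemma \ref{lem:net} ii),
\[
\rho(u_\gamma)\ge m^{-3/2}\,\Psi(4C^2/m)\ge m^{-3/2}\Bigl(\frac m{10C^2}\Bigr)^a .
\]
The logarithm of the right hand side is asymptotic to $m\sqrt{\log m}$, whereas $\log N=O(m)$. So (c) holds.

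Now let $u\in U$. The vector $\Theta(u)$ is an average of vectors $u_\lambda$ with $z_\lambda<1$, so it satisfies (a). It satisfies (b) by \eqref{eq:support} and Lemma \ref{lem:net} i), since $3m+8m+m+3m=15m$. Convexity of $\Psi$ gives
\[
\rho(\Theta(u))-\rho(u)\ge\int\psi(z_\lambda)\bigl(z_\lambda-\|\Theta(u)-u_\lambda\|^2\bigr)\,d\nu=Z(u)\,\|u-\Theta(u)\|^2\ge0,
\]
which proves (c). Finally, $z_\lambda<1$ implies $\langle u,u_\lambda\rangle>0$. Hence $\langle u,\Theta(u)\rangle>0$, and the supports meet.
\end{proof}

Put $\kappa=6a/m$. Thus $\kappa=O(1/\sqrt{\log m})$, and we may assume that $6\kappa<1$.

\begin{lem}\label{lem:cover}
There are $M=e^{O(m)}$ and $\eta_0=\eta_0(d,m)>0$ such that, for $u\in U$ and $0<\eta\le\eta_0$, the set $\Theta(U\cap B(u,\eta))$ is covered by at most $M$ balls of radius $6\kappa\eta$ with centers in $U$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:net} i), the numerator and denominator of $\Theta$ are of class $C^2$ on $\cL$, and they and their first two derivatives are bounded in terms of $d$ and $m$. At $u\in U$, the derivative of $\Theta$ is
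\[
T(\xi)=\frac2{Z}\int\Psi''(z_\lambda)\,\langle u_\lambda-u,\xi\rangle\,(u_\lambda-\Theta(u))\,d\nu .
\]
From \eqref{eq:kernel}, Lemma \ref{lem:net} i) and $Z\ge16aN$ we obtain
\[
\int z_\lambda\Psi''(z_\lambda)\,d\nu\le2aZ+16a^2N\le3aZ,\qquad\int\Psi''(z_\lambda)\,d\nu\le3amZ .
\]
The second estimate gives $\|T\|\le12am=2m^2\kappa$. Replacing $\Theta(u)$ by $u$ in the formula for $T$ changes it by an operator of rank $\le1$. By the first estimate, the result is a positive operator of trace $\le6a$, whose $j$-th eigenvalue is thus $\le 6a/j$. So the singular values of $T$ satisfy
\[
\sigma_1\le2m^2\kappa,\qquad\sigma_{j+1}\le\kappa m/j\quad(j\ge1).
\]
It follows that $T$ maps the unit ball to within distance $\kappa$ of an $(m+1)$-dimensional solid ellipsoid $\Omega$ with semiaxes $2m^2\kappa$ and $\kappa m/j$, $1\le j\le m$. All these semiaxes are $\ge\kappa$. The balls of radius $\kappa/2$ around the points of a maximal $\kappa$-separated subset of $\Omega$, taken in the span of $\Omega$, are therefore disjoint and contained in $\frac32\Omega$. Comparing volumes, the subset has at most
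\[
M=3^{m+1}\cdot2m^2\cdot m^m/m!=e^{O(m)}
\]
points. So the image of the unit ball under $T$ is covered by at most $M$ balls of radius $2\kappa$.

The second derivative of $\Theta$ is bounded on a uniform neighborhood of $U$. Hence for small $\eta_0$ the set $\Theta(B(u,\eta))$ is covered by at most $M$ balls of radius $3\kappa\eta$. Discard those that miss $U$, move the centers of the others into $U$, and double the radius.
\end{proof}

\subsection{The attractor}
Let $\cU$ be the set of isomorphism classes of triples $(Y,g,u)$, where $(Y,g)$ is $\infty$-free and $u\in U(Y,g)$. Both $\Theta$ and the translations act on $\cU$. Translation by $1$ is implemented by an automorphism of the pair, so we get an action of $\T$.

We topologize $\cU$ as follows. Let $\cK\subset C[0,1]$ be the compact set of $L$-Lipschitz functions bounded by $L$; its uniform and $L^2$ topologies agree. For $1\le p\le d^{15m+1}$, let $\cT_p$ be the compact zero-dimensional space of $\infty$-free pairs with distinct marked vertices $y_1,\dots,y_p$ such that all $\dist(y_i,y_j)$ and $\dist(y_i,gy_i)$ are $\le15m$. Let $\tilde\cU_p$ be the set of classes of such marked pairs together with a $u\in U(Y,g)$ supported in $\{y_1,\dots,y_p\}$. Recording the functions $u(y_i,\cdot)|_{[0,1]}$ embeds $\tilde\cU_p$ in $\cT_p\times\cK^p$.

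Our constructions are local. By \eqref{eq:support}, there is a radius $R=R(d,m)$ such that conditions (a) and (b), the number $\rho(u)$ and the function $\Theta(u)|_{Y\times[0,1]}$ can be read off from $u|_{Y\times[0,1]}$, the $R$-ball around $y_1$, and the partial map induced by $g$ on that ball. Moreover (a) and (b) are closed conditions, and $\rho$ and $\Theta$ are continuous in $u$. So $\tilde\cU_p$ is closed in $\cT_p\times\cK^p$.

Give $\cU$ the quotient topology from $\tilde\cU=\bigsqcup_p\tilde\cU_p$. Two markings of one triple share a vertex, because $\supp u\neq\emptyset$. Hence the doubly marked triples form a compact space, and its image in $\tilde\cU\times\tilde\cU$ is the equivalence relation that defines $\cU$. This relation is thus closed, and $\cU$ is compact and metrizable.

A sequence $(Y_i,g_i,u_i)$ converges to $(Y,g,u)$ in $\cU$ whenever there are isomorphisms between larger and larger balls around the supports which intertwine $g_i$ with $g$ and carry $u_i|_{Y_i\times[0,1]}$ to functions converging uniformly to $u|_{Y\times[0,1]}$. Indeed, on passing to a subsequence, the transported supports are constant and serve as a marking. By this criterion and locality, the map $\Theta$, the action of $\T$, and the equivariant map
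\begin{equation}\label{map:EU}
|\cE^\infty|\to\cU,\qquad(Y,g,\gamma)\mapsto(Y,g,u_\gamma)
\end{equation}
are continuous.

\begin{lem}\label{lem:nofix}
The action of $\T$ on $\cU$ has no fixed points.
\end{lem}
\begin{proof}
Suppose that $(Y,g,u)$ is fixed. For each $\theta$ there is then an automorphism $\alpha_\theta$ of the pair with $u(y,t+\theta)=u(\alpha_\theta y,t)$ for all $y$ and $t$. Choose $(y,t_0)$ with $u(y,t_0)\ne0$. For small $\theta$, the vertex $\alpha_\theta y$ lies in the finite set where $u(\cdot,t_0)\ne0$. So $\alpha_\theta y=\alpha_{\theta'}y$ for distinct and arbitrarily close $\theta,\theta'$. The continuous function $u(y,\cdot)$ thus has arbitrarily small periods, and is constant. Hence $u(g^{-n}y,t_0)=u(y,t_0+n)\ne0$ for all $n$. This contradicts (b), since the orbit of $y$ is infinite.
\end{proof}

\begin{prop}\label{prop:dim}
The compact $\T$-space $\cB=\bigcap_n\Theta^n(\cU)$ has dimension at most
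\[
D=\frac{\log(d^{15m}M)}{\log(1/(6\kappa))}=O(m/\log\log m).
\]
\end{prop}
\begin{proof}
Let $\tilde\cB_p\subset\tilde\cU_p$ be the preimage of $\cB$. Its fiber over a point $(Y,g,y_1,\dots,y_p)$ of $\cT_p$ is the set $\Phi$ of elements of $\bigcap_n\Theta^n(U(Y,g))$ supported in the marked vertices.

If $u\in U$ and $\Theta^n(u)\in\Phi$, then by Lemma \ref{lem:invariant} the support of $u$ lies within distance $15m(n+1)$ of $y_1$. By compactness of $\cK$, the elements of $U$ whose support contains a given vertex are covered by $C_0$ balls of radius $\eta_0$ with centers in $U$, where $C_0$ does not depend on the vertex. Applying Lemma \ref{lem:cover} $n$ times, we cover $\Phi$ by at most
\[
C_0\,d^{15m(n+1)+1}M^n
\]
balls of radius $(6\kappa)^n\eta_0$. Since $n$ is arbitrary, $\Phi$ has Hausdorff dimension $\le D$ for the norm of $\cL$. By (D1) and (D2), $\dim\tilde\cB_p\le D$.

Let $\cB_p\subset\cB$ be the set where the support has exactly $p$ elements. Its preimage in $\tilde\cB_p$ maps onto it by a closed map, whose fibers are the orbits of the symmetric group permuting the marking. This is therefore an orbit map, so it is open, and $\dim\cB_p\le D$ by (D3). Having support of size $\le p$ is a closed condition. Thus $\cB_p$ is locally closed, and is a countable union of closed subsets of $\cB$. Now apply (D4).
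\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Put $\omega(m)=\lceil D/2\rceil$. By Lemmas \ref{lem:gysin} and \ref{lem:nofix} and Proposition \ref{prop:dim}, $c^{\omega(m)}=0$ in $H^*_\T(\cB)$. By continuity, it vanishes in $H^*_\T(\Theta^n(\cU))$ for some $n$. Composing \eqref{map:EU} with $\Theta^n$ gives an equivariant map $|\cE^\infty|\to\Theta^n(\cU)$, so it vanishes in $H^*_\T(|\cE^\infty|)$. By Lemma \ref{lem:limit} and continuity, it vanishes in $H^*_\T(|F^\ell|)$ for some finite $\ell$. As $S$ is the cap product with $c$, the theorem follows.
\end{proof}

\section{Periodicity and Chern characters}\label{sec:chern}

In this section $\cG$ is a Hausdorff ample groupoid and $\Q\subset k$. For $\ell<\infty$, let $W_\ell\subset\cG^{\Iso}$ be the set of elements of order at least $\ell$, including those of infinite order. It is clopen in $\cG^{\Iso}$, because $X$ is clopen in $\cG$. Hence $\cc(\Gamma(\cG^{\fin}))$ is the increasing union of the direct summands $\cc(\Gamma(\cG^{\Iso}\setminus W_\ell))$ of $\bH^{\cyc}(\cG)$, and its cyclic homology injects into that of $\bH^{\cyc}(\cG)$. By Lemma \ref{lem:exact} and Theorem \ref{thm:mu}, we get an exact sequence
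\begin{equation}\label{seq:fin}
0\to HC_*(\cG,\cG^{\fin})\to HC_*(\cA_k(\cG))\to HC_*(\cG,\cG^\infty)\to0 .
\end{equation}

\begin{thm}\label{thm:nil}
Let $K=K^{-1}$ be a union of $d\ge2$ compact open bisections. Let $m$ be large, let $\ell=\ell(d,m)$ be as in Theorem \ref{thm:loops}, and let $W$ be $W_\ell$ or $\cG^\infty$. Then $S^{2\omega(m)}=0$ on the cyclic homology of $V=\cc(\Gamma(W)^{\le m})$.
\end{thm}
\begin{proof}
For $x\in X$, put $Y_x=\{y\in\cG: r(y)=x,\ |y|<\infty\}$, and join distinct $y,y'\in Y_x$ if $y^{-1}y'\in K$. This is a connected graph with degrees $\le d$, and $\dist(y,y')=|y^{-1}y'|$. Left multiplication by an arrow $g$ of finite length is an isomorphism $Y_{s(g)}\to Y_{r(g)}$.

Let $(g_0,\dots,g_j)\in\Gamma(W)^{\le m}_j$ and $g=g_0\cdots g_j$. The group generated by $g$ acts freely on $Y_{r(g)}$, so $(Y_{r(g)},g)$ is an $\ell$-free pair. The vertices $x_i=g_0\cdots g_i$, $0\le i\le j$, determine a $j$-loop in it. We obtain a map
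\[
\Gamma(W)^{\le m}\to\cE^\ell .
\]
It is a map of cyclic sets. Indeed, multiplying $g_i$ and $g_{i+1}$ omits $x_i$, and inserting a unit after $g_i$ repeats $x_i$. The loop of $(g_j,g_0,\dots,g_{j-1})$ is the image of $(x_{i-1})_i$ under left multiplication by $g_j$.

The map is also continuous. The vertices of a ball around $x_0$ are the elements of range $r(g)$ in products of boundedly many of the given bisections. Since $\cG$ is Hausdorff, all of the following are clopen conditions on $(g_0,\dots,g_j)$: that a given product has an element of that range, that this element equals $x_i$, and that two such elements are equal, adjacent, or related by $g$. So every $R$-type is locally constant.

Thus the composite $\pi:\Gamma(W)^{\le m}\to F^\ell$ is a locally constant cyclic map. Define
\[
\delta:V\to V\times\Q[F^\ell],\qquad\delta(f)=\sum_{b\in F^\ell_j}f\chi_{\pi^{-1}(b)}\otimes b\quad(f\in V_j).
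\]
Each structure map $\alpha$ acts on $V$ by push-forward, so it sends functions supported in $\pi^{-1}(b)$ to functions supported in $\pi^{-1}(\alpha(b))$. Hence $\delta$ is a map of cyclic $\Q$-modules. The augmentation of $\Q[F^\ell]$ gives a left inverse to $\delta$. Now apply Theorem \ref{thm:loops} and Lemma \ref{lem:kunneth}.
\end{proof}

\begin{thm}\label{thm:chern}
For all $i,n\ge0$, $\ch_{i,n}$ maps $K_i(\cA_k(\cG))$ into $HC_{i+2n}(\cG,\cG^{\fin})$.
\end{thm}
\begin{proof}
Given $\xi\in K_i(\cA_k(\cG))$, take $\Sigma$ and $(z_n)$ as in Lemma \ref{lem:chern}. Choose $K$ containing the supports of the elements of $\Sigma$. Let $\bar z_n$ be the restriction of $\mu(z_n)$ to $\Gamma(\cG^\infty)$. It is a cycle supported in length $\le i+2n+1$.

Fix $n$ and put $m=i+2(n+n')+1$. Because $\omega(m)=o(m)$, we may choose $n'$ so large that Theorem \ref{thm:nil} applies and $n'\ge2\omega(m)$. Then $\bar z_n=S^{n'}\bar z_{n+n'}$ is a boundary. The theorem follows from \eqref{seq:fin}.
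\end{proof}

If $\cG$ is torsionfree, then $HC_*(\cG,\cG^{\fin})=HC_*(\cG,X)$, which is $\bigoplus_{j\ge0}H_{*-2j}(\cG)$ by \cite[Theorem 1.1 iii)]{acm}. This gives the last assertion of Theorem \ref{thm:main} iii).

\begin{thm}\label{thm:order}
For each $d\ge1$ there is a finite $\ell$, independent of $\cG$ and $k$, such that $D_0(e)\in H_0(\cG,\cG^{\Iso}\setminus W_\ell)$ for every idempotent matrix $e$ whose entries are supported in a union of $d$ compact open bisections.
\end{thm}
\begin{proof}
Use Theorem \ref{thm:loops} with degree bound $2d$. Fix a large $m=2n+1$ with $n\ge2\omega(m)$ and put $\ell=\ell(2d,m)$. Let $K$ be the union of the given bisections and their inverses. Restrict the cycles of Lemma \ref{lem:chern} to $\Gamma(W_\ell)$. Then $\bar z_n$ is supported in length $\le m$, so $\bar z_0=S^n\bar z_n$ is a boundary by Theorem \ref{thm:nil}.
\end{proof}

\section{The integral trace conjecture}\label{sec:integral}

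In this section $k=\Z$ and all groupoids are Hausdorff. By Theorem \ref{thm:mu},
\begin{equation}\label{eq:split}
HH_0(\cA_\Z(\cG))=H_0(\cG)\oplus H_0(\cG,\cG^{\Iso}\setminus X).
\end{equation}

\subsection{Two positive cases}

\begin{coro}\label{coro:tf}
If $\cG$ is torsionfree and $\xi\in K_0(\cA_\Z(\cG))$, then the second component of $D_0(\xi)$ in \eqref{eq:split} has finite order.
\end{coro}
\begin{proof}
By Theorem \ref{thm:chern} for $\cA_\Q(\cG)$, it vanishes after tensoring with $\Q$.
\end{proof}

The next proof combines Theorem \ref{thm:chern} with the $p$-adic argument that Linnell \cite{linnell} used for groups.

\begin{thm}\label{thm:discrete}
If $W=\cG^{\Iso}\setminus X$ is discrete, then \eqref{eq:conj} holds.
\end{thm}
\begin{proof}
The group $H_0(\cG,W)$ is free on the conjugacy classes $O\subset W$. For an idempotent matrix $e$, the coefficient of $D_0(e)$ at $O$ is $t_O=\sum_{g\in O}\tr e(g)$. Only finitely many $t_O$ are nonzero. By Theorem \ref{thm:chern} over $\Q$, the corresponding classes have finite order.

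A \emph{word} of length $l$ is a sequence $w=((g_1,i_1),\dots,(g_l,i_l))$, where the $i_j$ are matrix indices and $g_1\cdots g_l$ is defined and lies in $W$. Its class is that of $g_1\cdots g_l$. Its weight is $e(w)=\prod_je_{i_j,i_{j+1}}(g_j)$, with $i_{l+1}=i_1$. Since $W$ is closed and discrete, only finitely many words of each length have nonzero weight. Rotation preserves class and weight. As $e^l=e$, the number $t_O$ is the total weight of the words of length $l$ and class $O$.

Let $p$ be prime and $l=p^j$. Words that are not $p$-th powers lie in rotation orbits of size $p^j$, so their total weight is divisible by $p^j$. The remaining words are $w=v^p$, with $e(w)=e(v)^p$. If the rotation orbit of $v$ has size $p^i$, then $e(v)$ is a $p^{j-1-i}$-th power, and so $p^ie(v)^p\equiv p^ie(v)\pmod{p^j}$. Summing over orbits,
\[
t_O\equiv\sum_{(O')^p=O}t_{O'}\pmod{p^j}.
\]
Since $j$ is arbitrary, this is an equality. Iterating, $t_O=\sum_{(O')^n=O}t_{O'}$ for all $n\ge1$. Take for $n$ a common multiple of the orders of the classes with $t_{O'}\ne0$. Their $n$-th powers consist of units, so $t_O=0$.
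\end{proof}

\subsection{A counterexample}
Let $p$ be prime and $C_p=\langle t\rangle$. For a ring $R$ and a commutative ring $B$, we have $HH_0(R\otimes B)=HH_0(R)\otimes B$.

\begin{prop}\label{prop:rim}
Let $\cH$ be an ample groupoid with compact unit space and $R=\cA_\Z(\cH)$. If $\eta\in K_0(R)$ vanishes in $K_0(R/pR)$, then there are $\xi\in K_0(R[C_p])$ and $\xi_0\in HH_0(R)$ such that
\[
D_0(\xi)=\xi_0\otimes(1+t+\dots+t^{p-1}),\qquad p\,\xi_0=D_0(\eta).
\]
In particular, if $D_0(\eta)\ne0$, then \eqref{eq:conj} fails for $\cH\times C_p$.
\end{prop}
\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. Rim's square presents $\Z[C_p]$ as the pullback of the surjections $\Z\to\Z/p\leftarrow\Z[\zeta]$. As $R$ is flat over $\Z$, the ring $R[C_p]$ is the pullback of $R\to R/pR\leftarrow R\otimes\Z[\zeta]$. So the sequence
\[
K_0(R[C_p])\to K_0(R)\oplus K_0(R\otimes\Z[\zeta])\to K_0(R/pR)
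\]
is exact \cite[Section 3]{milnor}. Choose $\xi$ mapping to $(\eta,0)$ and write $D_0(\xi)=\sum_{i=0}^{p-1}\xi_i\otimes t^i$. Setting $t=\zeta$ gives zero, so all the $\xi_i$ are equal. Setting $t=1$ gives $p\xi_0=D_0(\eta)$. For the last assertion, note that $\cA_\Z(\cH\times C_p)=R[C_p]$ and that $H_0(\cH\times C_p)\subset HH_0(R)\otimes1$.
\end{proof}

\begin{thm}\label{thm:counter}
Let $E$ be the graph with one vertex and three loops $x,y,z$. Let $C_6=\langle\sigma\rangle\times C_3$ act on $E$ so that $\sigma$ exchanges $y$ and $z$ and $C_3$ acts trivially, with cocycle $\phi(g,e)=g$. Then the Exel--Pardo groupoid $\cG=\cG(C_6,E,\phi)$ of \cite{ep} is Hausdorff and does not satisfy \eqref{eq:conj}.
\end{thm}
\begin{proof}
The action is pseudo-free, since $\phi(g,e)=1$ only for $g=1$. We have $\cG=\cH\times C_3$, where $\cH=\cG(\langle\sigma\rangle,E,\phi)$. Explicitly, $\cH$ has unit space $X=\{x,y,z\}^{\N}$ and arrows
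\[
(\alpha\,g(v),\ |\alpha|-|\beta|,\ g,\ \beta v)\in X\times\Z\times\langle\sigma\rangle\times X .
\]
Here $\alpha,\beta$ are finite words, $v\in X$, and $g$ acts letter by letter. Letting $v$ vary gives the basic bisections $\alpha g\beta^*$. The inclusion of $\cH$ in the product is continuous, so $\cH$ and $\cG$ are Hausdorff. In $R=\cA_\Z(\cH)$ we have $e^*f=\delta_{e,f}$ for edges $e,f$, and
\[
xx^*+yy^*+zz^*=1,\qquad\sigma^2=1,\qquad\sigma x=x\sigma,\qquad\sigma y=z\sigma ,
\]
together with the adjoints of these relations. We apply Proposition \ref{prop:rim} with $p=3$ and $\eta=[1]$.

First we show that $D_0([1])\ne0$. Give every cylinder set of $X$ mass $1\in\Z/2$. This is finitely additive, because each cylinder is the union of three cylinders of the next level. It is $\cH$-invariant, because the basic bisections map cylinders to cylinders. So it defines a homomorphism $H_0(\cH)\to\Z/2$ which is nonzero on $\chi_X$. By \eqref{eq:split}, $D_0([1])\ne0$.

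Next we show that $[1]=0$ in $K_0(R/3R)$. In $R/3R$ we have the idempotent $P=(1+\sigma)/2$. It commutes with $xx^*$, so it is the sum of the orthogonal idempotents $xx^*P$ and $(yy^*+zz^*)P$. The first is equivalent to $P$, since
\[
(xP)(Px^*)=xx^*P,\qquad(Px^*)(xP)=P .
\]
The second is equivalent to $1$. Indeed, for $b=(1+\sigma)y$ and $b'=y^*P$ we have
\[
b'b=y^*(y+z\sigma)=1,\qquad bb'=(yy^*+zz^*\sigma)P=(yy^*+zz^*)P .
\]
Hence $[P]=[P]+[1]$, and so $[1]=0$.
\end{proof}

\begin{rem}\label{rem:open}
The obstruction in Theorem \ref{thm:counter} is torsion, because $[1]=3[1]$ in $K_0(R)$. By Proposition \ref{prop:rim}, if \eqref{eq:conj} always held modulo torsion, then the kernel of the natural map $H_0(\cH)\to K_0(\cA_{\Z/p}(\cH))$ would be a torsion group, for every prime $p$ and every Hausdorff ample $\cH$ with compact unit space. This is an injectivity statement for assembly in characteristic $p$, to which our methods do not apply.
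\end{rem}

\begin{thebibliography}{99}
\bibitem{acm} G. Arnone, G. Corti\~nas and D. Mukherjee, \emph{Homology of Steinberg algebras}, arXiv:2412.15112.
\bibitem{bass} H. Bass, \emph{Euler characteristics and characters of discrete groups}, Invent. Math. 35 (1976).
\bibitem{bn} J.-L. Brylinski and V. Nistor, \emph{Cyclic cohomology of \'etale groupoids}, $K$-Theory 8 (1994).
\bibitem{burghelea} D. Burghelea, \emph{The cyclic homology of the group rings}, Comment. Math. Helv. 60 (1985).
\bibitem{cm} D. Comaniciu and P. Meer, \emph{Mean shift: a robust approach toward feature space analysis}, IEEE Trans. Pattern Anal. Mach. Intell. 24 (2002).
\bibitem{cl} G. Corti\~nas and X. Li, \emph{Discretisation in algebraic $K$-theory of independent ample groupoids and their Steinberg algebras}, arXiv:2610.38791.
\bibitem{crainic} M. Crainic, \emph{Cyclic cohomology of \'etale groupoids: the general case}, $K$-Theory 17 (1999).
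\bibitem{do} A. Douady and J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris 290 (1980).
\bibitem{eckmann} B. Eckmann, \emph{Cyclic homology of groups and the Bass conjecture}, Comment. Math. Helv. 61 (1986).
\bibitem{emmanouil} I. Emmanouil, \emph{On a class of groups satisfying Bass' conjecture}, Invent. Math. 132 (1998).
\bibitem{engelking} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.
\bibitem{ep} R. Exel and E. Pardo, \emph{Self-similar graphs, a unified treatment of Katsura and Nekrashevych $C^*$-algebras}, Adv. Math. 306 (2017).
\bibitem{hw} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.
\bibitem{jor} R. Ji, C. Ogle and B. Ramsey, \emph{Relatively hyperbolic groups, rapid decay algebras, and a generalization of the Bass conjecture}, arXiv:0707.3658.
\bibitem{linnell} P. A. Linnell, \emph{Decomposition of augmentation ideals and relation modules}, Proc. London Math. Soc. 47 (1983).
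\bibitem{loday} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.
\bibitem{milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, 1971.
\bibitem{oai1} OpenAI, \emph{The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture}, preprint, September 24, 2026, \texttt{github.com/openai/math}.
\bibitem{oai2} OpenAI, \emph{The $\ell^1$-Bass conjecture for discrete groups}, preprint, October 5, 2026, \texttt{github.com/openai/math}.
\bibitem{pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique.
\bibitem{stein} B. Steinberg, \emph{A groupoid approach to discrete inverse semigroup algebras}, Adv. Math. 223 (2010).
\end{thebibliography}

\end{document}
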